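\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}^{1,\infty}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\mathfrak{d}}

\title{Dixmier Traces and Weyl Laws for Arbitrary Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a positive measure $\mu$ on a closed Riemannian manifold of dimension $n$, necessary and sufficient conditions are given for the operator $(1+\Delta)^{-n/4}\mu(1+\Delta)^{-n/4}$ to belong to the Dixmier--Macaev ideal, and to each weak Schatten class $\cL^{p,\infty}$, $1\le p<\infty$. The positive integrable functions that satisfy Connes' integration formula are characterised, as are those that satisfy Weyl's law. All the conditions are expressed through the masses of balls and their differences.

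It follows that the known sufficient condition $L\log L$ is the best rearrangement invariant condition for the weak trace class, but not for the integration formula, for which the best one is found. In dimension two, the results describe all potentials $V\ge0$ for which $-\Delta-\alpha V$ has $O(\alpha)$ bound states, and all those for which the number of bound states has Weyl asymptotics.
\end{abstract}

\section{Introduction}

Let $\lambda_1(X)\ge\lambda_2(X)\ge\dots$ be the singular values of a compact operator $X$, and let $N(t;X)$ be the number of them that exceed $t$. We write $\cL^p$ for the Schatten classes and set
$$
\cL^{p,\infty}:=\{X \mid \sup_{t>0}t^pN(t;X)<\infty\},\qquad
\cM:=\Big\{X \Bigm| \sup_k\frac1{\log(1+k)}\sum_{j\le k}\lambda_j(X)<\infty\Big\}.
$$
The Dixmier--Macaev ideal $\cM$, which is denoted $\cL^{1,\infty}$ in \cite{LPS}, strictly contains the weak trace class $\cL^{1,\infty}$. A dilation invariant generalised limit $\omega$ defines a Dixmier trace on $\cM$ by
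$$
\Tr_\omega(X):=\omega\Big(\Big\{\frac1{\log(1+k)}\sum_{j\le k}\lambda_j(X)\Big\}_{k=1}^\infty\Big),\qquad X\ge0 .
$$

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge1$, with Laplacian $\Delta\ge0$ and volume element $dx$. Let $M_f$ denote multiplication by $f$, and set
$$
T_\Delta:=(1+\Delta)^{-n/2},\qquad S_f:=T_\Delta^{1/2}M_fT_\Delta^{1/2},\qquad c:=\frac1{(4\pi)^{n/2}\,\Gamma(\frac n2+1)} .
$$
Connes' integration formula \cite{C} is the identity
\begin{equation}\label{eq:connes}
\Tr_\omega(S_f)=c\int_Mf\,dx ,
\end{equation}
first proved for smooth $f$. Lord, Potapov and Sukochev \cite{LPS} showed that the unsymmetrised operator $M_fT_\Delta$ is in $\cM$ exactly when $f\in L^2$, and that its Dixmier trace is then the integral. For $S_f$ they proved \eqref{eq:connes} for $f\in L^{1+\epsilon}$ on flat tori, and they found $f\in L^1$ with $S_f\notin\cM$. Lord, Sukochev and Zanin \cite{LSZ} reached $L\log L$ on $\RR^n$. The strongest general result on manifolds is the following Weyl law. It goes back to Solomyak \cite{So} for even-dimensional domains, and is due in this form to Rozenblum \cite{Ro}, Sukochev and Zanin \cite{SZ1,SZ2} and Ponge \cite{Po}.

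\begin{thm}\label{thm:known}
Let $f\in L\log L(M)$ be real. Then $S_f\in\cL^{1,\infty}$, and the number $N_\pm(t;S_f)$ of eigenvalues of $\pm S_f$ above $t$ satisfies $tN_\pm(t;S_f)\to c\int f_\pm\,dx$ as $t\to0$. In particular \eqref{eq:connes} holds.
\end{thm}

No larger Orlicz space will do \cite{SZ3}, but membership of $L\log L$ is not necessary. For $n=2$ the question is equivalent to a well-known problem on the number of bound states of $-\Delta-\alpha V$ in the plane. Sufficient conditions for this number to be $O(\alpha)$ appear in \cite{So,BL,GN,LS2,Sh}. Birman and Laptev \cite{BL} showed that it can be $O(\alpha)$ while Weyl's law fails. Laptev and Solomyak found necessary and sufficient conditions for radial potentials \cite{LS1}, and recorded in (\cite{LS2}, \S1.1) that no description of either class of potentials was known in general. For singular measures in place of $f$, there are estimates under Ahlfors regularity and asymptotics on rectifiable sets \cite{RS,Ro}, and results on the exponent of eigenvalue decay \cite{KN}. Two-sided estimates for general measures were recently obtained in the subcritical case \cite{NR}, where the order of the operator is less than $n$.

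In this paper we give necessary and sufficient conditions for all positive functions and measures, in every dimension. To our knowledge these are the first such conditions without symmetry or regularity assumptions. Membership of $\cM$ and the formula \eqref{eq:connes} are decided by one explicit integral (Theorem \ref{thm:zeta} and Corollary \ref{cor:connes}). Membership of $\cL^{p,\infty}$ and Weyl's law are decided by a packing number for balls (Theorems \ref{thm:weak} and \ref{thm:weyl}). Functions that change sign are treated only through their absolute values; we do not characterise the effect of cancellation.

Several ingredients of the proofs are classical. Piecewise polynomial approximation on a partition adapted to the measure is the method of Birman and Solomyak \cite{BS,So}. Lower bounds from test functions on balls and annuli are used in \cite{Ko,GNY}. The grouping of scales into blocks of doubling logarithmic length appears in \cite{So,BL}. The model operator of Lemma \ref{lem:tree} is a Hardy operator on a tree, of the kind studied in \cite{EHL,ARS}.

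Section \ref{sec:main} states the results and Section \ref{sec:ex} gives examples. Section \ref{sec:tech} proves the two theorems on general measures. Section \ref{sec:fun} proves the results on integrable functions.

\section{Statement of Main Results}\label{sec:main}

\subsection{Preliminaries on Measures}

Let $d$ be the distance on $M$ and $B(x,r)$ the open ball. Fix $R_0\in(0,1)$ smaller than half the injectivity radius. Constants $C$ depend only on $M$ and $R_0$, and on any parameter shown as a subscript.

A \emph{measure} is always a finite positive Borel measure on $M$ without atoms. (An atom would make the following map unbounded.) Define
$$
A_\mu:C^\infty(M)\subset L^2(M)\to L^2(M,\mu),\qquad A_\mu v:=T_\Delta^{1/2}v .
$$
If $A_\mu$ is bounded, set $S_\mu:=A_\mu^*A_\mu$ and $N_\mu(t):=N(t;S_\mu)$. If $A_\mu$ is unbounded or not compact, we put $N_\mu(t)=\Tr(S_\mu^s)=\infty$. A function $0\le f\in L^1(M)$ is identified with the measure $f\,dx$. For complex $f$ with $S_{|f|}$ bounded, $S_f$ is defined by linearity. Both conventions agree with the notation of the introduction.

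\subsection{Preliminaries on Residues of Zeta Functions}

We use the following known facts; see (\cite{CRSS}, Thm 4.5) for (i), and (\cite{CN}, p.~306) together with \cite{LSS} for (ii).

\begin{thm}\label{thm:res}
Let $X\ge0$ be compact and $z(X):=\limsup_{s\to1^+}(s-1)\Tr(X^s)$.
\begin{itemize}
\item[(i)] $X\in\cM$ if and only if $z(X)<\infty$, and then $\Tr_\omega(X)\le e\,z(X)$.
\item[(ii)] For $X\in\cM$, the value $\Tr_\omega(X)$ is independent of $\omega$ if and only if $\lim_{s\to1^+}(s-1)\Tr(X^s)$ exists. In that case the two are equal.
\end{itemize}
\end{thm}

\subsection{Results on Dixmier Traces}

For a measure $\mu$ and $s>1$ set
$$
Z_\mu(s):=\int_M\int_0^1\Big(\mu(B(x,r))\log\frac1r\Big)^{s-1}\frac{dr}r\,d\mu(x)\in[0,\infty].
$$

\begin{thm}\label{thm:zeta}
There are constants $C$ and $s_0>1$ such that, for every measure $\mu$ and $1<s<s_0$,
\begin{equation}\label{eq:zeta}
\big(1-C(s-1)^{1/4}\big)\,nc\,Z_\mu(s)\le\Tr(S_\mu^s)\le\big(1+C(s-1)\big)\,nc\,Z_\mu(s).
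\end{equation}
Hence $S_\mu\in\cM$ if and only if $\limsup_{s\to1^+}(s-1)Z_\mu(s)<\infty$. In that case $\Tr_\omega(S_\mu)$ is independent of $\omega$ if and only if $(s-1)Z_\mu(s)$ has a limit as $s\to1^+$, and then
$$
\Tr_\omega(S_\mu)=nc\lim_{s\to1^+}(s-1)Z_\mu(s).
$$
\end{thm}

\begin{cor}\label{cor:connes}
Let $0\le f\in L^1(M)$. Then $S_f\in\cM$ and \eqref{eq:connes} holds for all $\omega$ if and only if
$$
\lim_{s\to1^+}(s-1)Z_f(s)=\frac1n\int_Mf\,dx .
$$
In that case \eqref{eq:connes} holds also for every complex function $g$ with $|g|\le f$.
\end{cor}

\subsection{Results on Eigenvalues and Weyl's Law}

\begin{dfn}\label{dfn:pack}
A \emph{packing} is a finite ordered list of triples $(x_j,r_j,R_j)$, $1\le j\le J$, with $x_j\in M$ and $0<2r_j\le R_j\le R_0$. The $j$-th triple has \emph{modulus} $\log(R_j/r_j)$ and \emph{weight}
$$
w_j:=\log\frac{R_j}{r_j}\cdot\mu(E_j),\qquad E_j:=B(x_j,r_j)\setminus\bigcup_{i<j}B(x_i,R_i).
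$$
Let $\Pi_\mu(t)$ be the supremum of the lengths $J$ of packings whose weights all exceed $t$. Let $\Pi_\mu(t,L)$ be the same supremum when, in addition, all moduli are at least $L$.
\end{dfn}

The sets $E_j$ are pairwise disjoint. Deleting triples from a packing does not decrease the weights of those that remain.

\begin{thm}\label{thm:weak}
For every measure $\mu$, and all $t>0$ and $p>0$,
\begin{equation}\label{eq:two}
\Pi_\mu(t)\le\int_{t/C}^\infty N_\mu(\tau)\frac{d\tau}\tau,\qquad
N_\mu(t)\le C_p\sum_{i=0}^\infty2^{-pi}\,\Pi_\mu(2^{-i}t).
\end{equation}
Hence, for $1\le p<\infty$,
\begin{equation}\label{eq:norm}
C_p^{-1}\sup_{t>0}t^p\Pi_\mu(t)\le\sup_{t>0}t^pN_\mu(t)\le C_p\sup_{t>0}t^p\Pi_\mu(t),
\end{equation}
and the same holds with $\limsup_{t\to0}$ in place of $\sup_{t>0}$. In particular, $S_\mu\in\cL^{p,\infty}$ if and only if $\Pi_\mu(t)=O(t^{-p})$ as $t\to0$.
\end{thm}

Weyl's law is governed by the packings of large modulus. Set
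$$
\dd(f):=\lim_{L\to\infty}\ \limsup_{t\to0}\ t\,\Pi_f(t,L)\in[0,\infty].
$$

\begin{thm}\label{thm:weyl}
Let $0\le f\in L^1(M)$. Then $\liminf_{t\to0}tN_f(t)\ge c\int f\,dx$, and
$$
C^{-1}\dd(f)\le\limsup_{t\to0}tN_f(t)-c\int_Mf\,dx\le C\,\dd(f).
$$
Thus $tN_f(t)\to c\int f\,dx$ if and only if $\dd(f)=0$. In that case $tN_\pm(t;S_g)\to c\int g_\pm\,dx$ for every real function $g$ with $|g|\le f$.
\end{thm}

\subsection{Rearrangements and Schr\"odinger Operators}

The criteria above depend on where $f$ is large, and not only on its distribution. They also determine the best conditions that use the distribution alone. Let $f^*$ be the decreasing rearrangement of $f$, and set
$$
\Phi_f(v):=\int_0^vf^*,\qquad Y_f(s):=\int_0^1\Phi_f(v)^s\Big(\log\frac1v\Big)^{s-1}\frac{dv}v,\qquad y(f):=\limsup_{s\to1^+}(s-1)Y_f(s).
$$

\begin{thm}\label{thm:ri}
Let $0\le f\in L^1(M)$, and let $g\ge0$ range over the functions equimeasurable with $f$.
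\begin{itemize}
\item[(i)] Every $S_g$ is in $\cM$ if and only if $y(f)<\infty$.
\item[(ii)] Every $S_g$ is in $\cM$ and satisfies \eqref{eq:connes} for all $\omega$ if and only if $y(f)=0$.
\item[(iii)] Every $S_g$ is in $\cL^{1,\infty}$ if and only if $f\in L\log L$.
\end{itemize}
\end{thm}

For a potential $V\ge0$ on $\RR^2$, let $\mathcal N(\alpha)$ be the supremum of the dimensions of subspaces of $C_c^\infty(\RR^2)$ on which $\int(|\nabla u|^2-\alpha V|u|^2)$ is negative definite. Weyl's law for bounded, compactly supported minorants of $V$ shows that $\mathcal N(\alpha)=O(\alpha)$ forces $V\in L^1$.

\begin{cor}\label{cor:schr}
Let $0\le V\in L^1(\RR^2)$, and let $f\,dx$ be the image of $V\,dx$ on the round sphere under inverse stereographic projection. For $1\le p<\infty$, we have $\mathcal N(\alpha)=O(\alpha^p)$ as $\alpha\to\infty$ if and only if $\Pi_f(t)=O(t^{-p})$ as $t\to0$. We have $\alpha^{-1}\mathcal N(\alpha)\to\frac1{4\pi}\int V$ if and only if $\dd(f)=0$.
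\end{cor}

\section{Examples}\label{sec:ex}

\begin{ex}
Suppose that $\mu(B(x,r))\le br^a$ for some $a,b>0$, and that the local dimension $\alpha(x)=\lim_{r\to0}\log\mu(B(x,r))/\log r$ exists $\mu$-a.e. With $\theta=s-1$ and $r=e^{-u/\theta}$,
$$
\theta Z_\mu(s)=\int_M\int_0^\infty(u/\theta)^\theta\,\mu\big(B(x,e^{-u/\theta})\big)^\theta\,du\,d\mu(x).
$$
The integrand tends to $e^{-\alpha(x)u}$ and is dominated by a multiple of $(1+u)e^{-au}$. By Theorem \ref{thm:zeta},
$$
\Tr_\omega(S_\mu)=nc\int_M\frac{d\mu(x)}{\alpha(x)}\qquad\text{for all }\omega .
$$
For rectifiable sets such a formula is due to Rozenblum \cite{Ro}. Here the dimension may be fractional and may vary with $x$. As a special case, \eqref{eq:connes} holds for every $f\ge0$ with $\int_{B(x,r)}f\le br^a$, since then $\alpha=n$ at $\mu$-almost every point.
\end{ex}

\begin{ex}
Suppose $f^*(v)=v^{-1}(\log\frac1v)^{-2}\beta(\log\log\frac1v)$ for small $v$, where $\beta(u)=1/u$ or $\beta(u)=1/(u\log u)$. In both cases $f\notin L\log L$, and $Y_f(s)$ is comparable to $\int_e^\infty\beta(u)^sdu$.

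If $\beta(u)=1/(u\log u)$, then $y(f)=0$. Every rearrangement of $f$ satisfies Connes' formula, although one of them gives an operator outside $\cL^{1,\infty}$.

If $\beta(u)=1/u$, then $0<y(f)<\infty$. Every rearrangement has finite Dixmier traces, but Connes' formula fails for one of them.
\end{ex}

\begin{ex}
Fix $x_0$, and set $\rho_k=\exp(-2^k)$ and $\eta_k=2^k\mu\{x\mid\rho_{k+1}\le d(x,x_0)<\rho_k\}$. List finitely many triples $(x_0,\rho_k,\rho_{k-1})$, with $k$ large and of fixed parity, in order of decreasing $k$. Their weights are at least $\eta_k/2$. So $S_\mu\in\cL^{1,\infty}$ requires $\{\eta_k\}$ to be in weak $\ell^1$. This is the type of condition found in \cite{BL,LS1}, and it corresponds to packings with a single centre.
\end{ex}

\section{Technical Results}\label{sec:tech}

Throughout this section $\mu$ is a measure and $\delta_j:=2^{-j}R_0$. We use Ky Fan's inequality $N(a+b;X+Y)\le N(a;X)+N(b;Y)$. We also use the domination principle (\cite{Si}, Thm 2.13): if $q$ is an even integer and two integral kernels satisfy $|X(x,y)|\le Y(x,y)$, then $\|X\|_q\le\|Y\|_q$ in the Schatten norm.

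\subsection{Kernels and Cubes}

We have $T_\Delta=\int_0^\infty T_r\,dr/r$, where $T_r:=\frac2{\Gamma(n/2)}r^ne^{-r^2(1+\Delta)}$. Let $k_r>0$ be the kernel of $T_r$. The short time expansion and the Gaussian upper bound for the heat kernel \cite{Ch,Gr} give, for $r\le R_0$,
\begin{gather}
|k_r(x,y)-nc|\le C\big(r^2+d(x,y)^2/r^2\big)\quad\text{if }d(x,y)\le r,\label{eq:heat1}\\
k_r(x,y)=\int_M\phi_r(x,z)\phi_r(y,z)\frac{dz}{r^n},\qquad0\le\phi_r(x,z)\le Ce^{-d(x,z)^2/(Cr^2)}.\label{eq:heat2}
\end{gather}
Here $\phi_r$ is a multiple of the heat kernel at time $r^2/2$. The kernel $G=\int_0^\infty k_r\,dr/r$ of $T_\Delta$ is symmetric and satisfies
\begin{equation}\label{eq:green}
|G(x,y)+nc\log d(x,y)|\le C,\qquad|\nabla_x^jG(x,y)|\le C_j\,d(x,y)^{-j},\quad j\ge1 .
\end{equation}
The first bound follows by integrating the heat kernel estimates. The second holds because $T_\Delta$ is a pseudodifferential operator of order $-n$ (\cite{St}, VI.4).

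Set $G_j:=\int_{\delta_j}^\infty k_r\,dr/r$, so that $0\le G_j\le C(j+1)$. Let $K$ and $K_j$ be the integral operators on $L^2(M,\mu)$ with kernels $G$ and $G_j$. Each $K_j$ is positive and of trace class.

\begin{lemma}\label{lem:K}
We have $\|A_\mu\|^2=\|K\|=\sup_j\|K_j\|$. If this is finite, then $K_j$ increases strongly to $K=A_\mu A_\mu^*$. In particular $K$ and $S_\mu$ have the same non-zero eigenvalues.
\end{lemma}
\begin{proof}
The kernel $G_j$ is that of $T_\Delta\Theta_j^2$, where the $\Theta_j\ge0$ are smoothing functions of $\Delta$ that increase strongly to $1$. So $K_j=(A_\mu\Theta_j)(A_\mu\Theta_j)^*$. Since $\Theta_jv\to v$ in $C^\infty(M)$ for smooth $v$, we get $\|A_\mu\|^2=\sup_j\|K_j\|$. When this is finite, $K_j$ increases strongly to $A_\mu A_\mu^*$. The remaining claims follow from $0\le G_j\nearrow G$ by monotone convergence.
\end{proof}

Embed $M$ smoothly in some $\RR^{n'}$ and intersect it with the half-open cubes of a suitably scaled dyadic grid. This gives nested finite partitions $\cD_0,\cD_1,\dots$ of $M$ into non-empty Borel sets, called \emph{cubes}, such that:
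\begin{itemize}
\item each $Q\in\cD_j$ has diameter less than $\delta_j$;
\item for $\Lambda\ge1$, a ball of radius $\Lambda\delta_j$ meets at most $C\Lambda^{n'}$ cubes of $\cD_j$.
\end{itemize}
We write $\gen Q=j$ for $Q\in\cD_j$, and regard cubes of different generations as distinct. A cube counts as its own ancestor and descendant.

\subsection{Proof of Theorem \ref{thm:zeta}}

By Theorem \ref{thm:res} it suffices to prove \eqref{eq:zeta}. Let $\theta=s-1\in(0,1)$, and set
$$
\Sigma_j:=\sum_{Q\in\cD_j}\mu(Q)^s,\qquad Z^*:=\log2\sum_{j\ge1}j^\theta\Sigma_j .
$$
The sequence $\Sigma_j$ is non-increasing. By H\"older's inequality, $(C2^{jn'})^{-\theta}\mu(M)^s\le\Sigma_j\le\mu(M)^s$. Summing the lower bound gives
\begin{equation}\label{eq:small}
\mu(M)^s\le C\theta Z^* .
\end{equation}
Lemma \ref{lem:K} and lower semicontinuity of the trace give $\Tr(S_\mu^s)=\sup_j\Tr(K_j^s)$, with infinite values allowed.

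\begin{lemma}\label{lem:ZZ}
$C^{-\theta}Z^*\le Z_\mu(s)\le C^\theta Z^*$.
\end{lemma}
\begin{proof}
Let $2^{-j}<r\le2^{1-j}$ and $x\in Q\in\cD_j$. The ball $B(x,r)$ contains $Q$, and it lies in the union $\widetilde Q$ of the cubes of $\cD_j$ within distance $2^{1-j}$ of $Q$. There are at most $C$ such cubes, so $\sum_Q\mu(\widetilde Q)^s\le C^s\Sigma_j$. By H\"older's inequality,
$$
\Sigma_j\le\int\mu(B(x,r))^\theta d\mu(x)\le\sum_Q\mu(Q)\mu(\widetilde Q)^\theta\le C^\theta\Sigma_j .
$$
The integral of $(\log\frac1r)^\theta dr/r$ over this range of $r$ lies between $(1+\theta)^{-1}(j\log2)^\theta\log2$ and $j^\theta\log2$. Now sum over $j\ge1$.
\end{proof}

\begin{prop}
$\Tr(S_\mu^s)\le(1+C\theta)\,nc\,Z^*$.
\end{prop}
\begin{proof}
Let $j\ge1$. Young's inequality for traces gives $s\Tr(K_j^\theta K_{j-1})\le\theta\Tr(K_j^s)+\Tr(K_{j-1}^s)$. Writing $v_{z,r}:=\phi_r(\cdot,z)\in L^2(M,\mu)$ and using \eqref{eq:heat2}, we obtain
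\begin{equation}\label{eq:step}
\Tr(K_j^s)-\Tr(K_{j-1}^s)\le s\Tr\big(K_j^\theta(K_j-K_{j-1})\big)
=s\int_{\delta_j}^{\delta_{j-1}}\!\!\int_M\langle K_j^\theta v_{z,r},v_{z,r}\rangle\frac{dz}{r^n}\frac{dr}r .
\end{equation}
In the rest of the proof, norms are those of $L^1(M,\mu)$ and $L^2(M,\mu)$. Jensen's inequality for the spectral measure and the bound $G_j\le Cj$ give
\begin{equation}\label{eq:jensen}
\langle K_j^\theta v,v\rangle\le\|v\|_2^{2-2\theta}\langle K_jv,v\rangle^\theta\le(Cj)^\theta\|v\|_2^{2-2\theta}\|v\|_1^{2\theta}.
\end{equation}
Put $m_j(x):=\mu(Q)$ for $x\in Q\in\cD_j$. For any $\psi\ge0$, H\"older's inequality gives
$$
\Big(\int\psi\,d\mu\Big)^s\le\Big(\int\frac\psi{m_j}\,d\mu\Big)^\theta\int\psi\,m_j^\theta\,d\mu\le\Big(\sum_{Q\in\cD_j}\sup_Q\psi\Big)^\theta\int\psi\,m_j^\theta\,d\mu .
$$
For $\psi=v_{z,r}$ or $\psi=v_{z,r}^2$, with $\delta_j\le r\le\delta_{j-1}$, the sum of suprema is at most $C$. Integrating in $z$ and using \eqref{eq:heat1} and \eqref{eq:heat2}, we find
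$$
\int\|v_{z,r}\|_2^{2s}\frac{dz}{r^n}\le C^\theta nc\,(1+C\delta_j^2)\Sigma_j,\qquad\int\|v_{z,r}\|_1^s\frac{dz}{r^n}\le C\Sigma_j .
$$
Apply H\"older's inequality in $z$ to \eqref{eq:jensen}, with exponents $s/(1-\theta)$ and $s/(2\theta)$. The right side of \eqref{eq:step} is then at most $s(Cj)^\theta nc\,(1+C\delta_j^2)\Sigma_j\log2$. Since $\Tr(K_0^s)\le C\mu(M)^s$, summation over $j$ gives
$$
\Tr(S_\mu^s)\le C\mu(M)^s+sC^\theta nc\,Z^* .
$$
The claim follows from \eqref{eq:small}.
\end{proof}

\begin{prop}
For small $\theta$, $\Tr(S_\mu^s)\ge(1-C\theta^{1/4})\,nc\,Z^*$.
\end{prop}
\begin{proof}
Set $\epsilon=\theta^{1/4}$ and $j_0=\lceil\epsilon^{-2}\rceil$. Define $h_i=\lceil\epsilon j_i\rceil$ and $j_{i+1}=j_i+h_i$. Then
$$
h_i\ge1/\epsilon,\qquad h_{i+1}\le(1+3\epsilon)h_i,\qquad j_{i+2}\le9h_i/\epsilon .
$$
Let $X_i:=K_{j_{i+1}}-K_{j_i}\ge0$. By \eqref{eq:heat1}, the kernel of $X_i$ on $Q\times Q$, for $Q\in\cD_{j_{i+1}}$, is at least
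$$
nc\,h_i\log2-C\ge(1-C\epsilon)\,nc\,h_i\log2 .
$$
We have $\Tr(X_i^s)\ge\sum_Q\langle X_ie_Q,e_Q\rangle^s$ for the orthonormal vectors $e_Q=\mu(Q)^{-1/2}\chi_Q$, $\mu(Q)>0$. Since $(\epsilon/C)^\theta\ge1-C\epsilon$, it follows that
$$
\Tr(X_i^s)\ge\big((1-C\epsilon)\,nc\,h_i\log2\big)^s\,\Sigma_{j_{i+1}}\ge(1-C\epsilon)\,nc\log2\sum_{j_{i+1}\le j<j_{i+2}}j^\theta\Sigma_j .
$$
Operator monotonicity of $X\mapsto X^\theta$ gives $\Tr((X+Y)^s)\ge\Tr(X^s)+\Tr(Y^s)$ for $X,Y\ge0$. So we may sum over $i$. By \eqref{eq:small}, the omitted terms satisfy
$$
\sum_{j<j_1}j^\theta\Sigma_j\le j_1^s\,\mu(M)^s\le C\epsilon^2Z^* .\qedhere
$$
\end{proof}

The two propositions and Lemma \ref{lem:ZZ} prove \eqref{eq:zeta}.

\subsection{Lower Bounds from Packings}

\begin{lemma}\label{lem:test}
For $0<2r\le R\le R_0$ and $x\in M$ there is $u\in C^\infty(M)$, equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,R)$, with $\|T_\Delta^{-1/2}u\|_2^2\le C/\log(R/r)$.
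\end{lemma}
\begin{proof}
Fix a smooth function $\psi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $I=\lfloor\log_2(R/r)\rfloor$, $\rho_i=2^{-i}R$ and $\psi_i=\psi(d(x,\cdot)/\rho_i)$. Put $u=I^{-1}\sum_{i=0}^{I-1}\psi_i$.

The bound $\|(1+\Delta)^a\psi_i\|_2\le C\rho_i^{n/2-2a}$ holds for $a=0$ and $a=n$ by differentiation. It therefore holds for $a=n/2$ by the Cauchy--Schwarz inequality. Thus $|\langle T_\Delta^{-1}\psi_i,\psi_k\rangle|\le C2^{-n(k-i)/2}$ for $k\ge i$, and $\langle T_\Delta^{-1}u,u\rangle\le C/I$.
\end{proof}

\begin{prop}\label{prop:lower}
If $S_\mu$ is compact, every packing of length $J$ satisfies $\prod_{j\le J}w_j\le C^J\prod_{j\le J}\lambda_j(S_\mu)$.
\end{prop}
\begin{proof}
We may assume that all $\mu(E_j)>0$. Let $u_j$ be the function of Lemma \ref{lem:test} for the $j$-th triple, and put $v_j=T_\Delta^{-1/2}u_j$. The vectors $e_j=\mu(E_j)^{-1/2}\chi_{E_j}$ are orthonormal in $L^2(M,\mu)$. For $i<j$ the function $u_i$ vanishes on $E_j$. So the matrix $\langle A_\mu v_i,e_j\rangle$ is triangular, with diagonal entries $\mu(E_j)^{1/2}$. Taking its determinant and using Hadamard's inequality,
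$$
\prod_j\mu(E_j)=\big|\langle(\wedge^JA_\mu)(v_1\wedge\dots\wedge v_J),e_1\wedge\dots\wedge e_J\rangle\big|^2\le\prod_j\lambda_j(S_\mu)\prod_j\|v_j\|_2^2 .
$$
Now apply Lemma \ref{lem:test}.
\end{proof}

\subsection{Finite Rank Approximation}

A \emph{stopping family} is a finite set $\cF$ of cubes that contains $\cD_0$. Write $|\cF|$ for the number of its cubes outside $\cD_0$. For $x\in M$, let $Q(x)$ be the cube of highest generation in $\cF$ that contains $x$, and let $\kappa(x):=\gen Q(x)$. For any cube $P$, let $\pi P$ be its ancestor of highest generation in $\cF$, and set
$$
\ell(P):=\gen P-\gen\pi P+1,\qquad P^\circ:=\{x\in P\mid\kappa(x)\le\gen P\},\qquad m(P):=\mu(P^\circ).
$$
The sets $Q^\circ$, $Q\in\cF$, partition $M$. For $Q\in\cF$ and each $l\ge1$, the sets $P^\circ$ with $\pi P=Q$ and $\ell(P)=l$ partition $Q^\circ$, and these partitions refine one another as $l$ grows.

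Fix an even integer $q\ge2$ and define
$$
\cE(\cF):=\sum_P\ell(P)^{q-1}m(P)^q .
$$

\begin{lemma}\label{lem:tree}
The operator $X$ on $L^2(M,\mu)$ with kernel $\sum_P\chi_{P^\circ}(x)\chi_{P^\circ}(y)$ satisfies $\|X\|_q^q\le C_q\,\cE(\cF)$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of cubes with $\ell(P)\in\{1,2,4,\dots\}$, and put $w(P)=\ell(P)m(P)$. For fixed $Q\in\cF$, the sum of $m(P)^q$ over the cubes with $\pi P=Q$ and $\ell(P)=l$ is non-increasing in $l$. Hence
$$
\sum_{P\in\mathcal P}w(P)^q\le C_q\,\cE(\cF).
$$
The kernel of $X$ is at most $\sum_{P\in\mathcal P}\ell(P)\chi_{P^\circ}(x)\chi_{P^\circ}(y)$. By the domination principle, $\|X\|_q\le\|\Gamma\|_q$, where $\Gamma$ is the Gram matrix of the vectors $\ell(P)^{1/2}\chi_{P^\circ}$, $P\in\mathcal P$.

For $h\ge0$, write $P'\prec_hP$ if $P'$ is a descendant of $P$ with $\pi P'=\pi P$ and $\ell(P')=2^h\ell(P)$. Then $\Gamma=\Gamma_0+\sum_{h\ge1}(\Gamma_h+\Gamma_h^*)$, where $\Gamma_h$ has the entry $2^{-h/2}w(P')$ in position $(P,P')$ if $P'\prec_hP$, and zeros elsewhere. The rows of $\Gamma_h$ have disjoint supports. So its singular values are the row norms $\sigma_P$, given by
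$$
\sigma_P^2=2^{-h}\sum_{P'\prec_hP}w(P')^2 .
$$
Put $a=\frac{q-2}{q-1}$ and $W_P=w(P)^q+\sum_{P'\prec_hP}w(P')^q$. Since $\sum_{P'\prec_hP}w(P')=2^hw(P)$, H\"older's inequality gives
$$
\sigma_P^2\le2^{-h}\big(2^hw(P)\big)^a\Big(\sum_{P'\prec_hP}w(P')^q\Big)^{1-a}\le2^{-h/(q-1)}W_P^{2/q}.
$$
Therefore $\|\Gamma_h\|_q\le2^{-h/(2q-2)}\big(2\sum_{P\in\mathcal P}w(P)^q\big)^{1/q}$, which is summable in $h$.
\end{proof}

\begin{prop}\label{prop:rank}
If $\cE(\cF)<\infty$, then $S_\mu$ is compact and $N_\mu(t)\le C|\cF|+C_q\,t^{-q}\cE(\cF)$ for all $t>0$.
\end{prop}
\begin{proof}
Let $\nu=n'+1$. For $Q\in\cF$ of generation $k\ge1$, choose $x_Q\in Q$ and define $g_Q(x,y)$ on $Q\times M$ as follows.
\begin{itemize}
\item If $d(y,x_Q)>2\delta_k$, it is the Taylor polynomial of $G(\cdot,y)$ of degree $\nu-1$, in normal coordinates at $x_Q$.
\item Otherwise it is the constant $nc\log(1/\delta_k)$.
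\end{itemize}
For $Q\in\cD_0$ put $g_Q=0$. We claim that, for $Q\in\cF$ of generation $k\ge0$,
\begin{equation}\label{eq:err}
|G(x,y)-g_Q(x,y)|\le C\sum_{l\ge k}\big(1+d(x,y)/\delta_l\big)^{-\nu},\qquad x\in Q,\ y\in M .
\end{equation}
In the first case, \eqref{eq:green} bounds the Taylor remainder by $C(\delta_k/d(y,x_Q))^\nu$, and the term $l=k$ suffices. In the second case, and when $k=0$, we have $d(x,y)\le C\delta_k$. The left side is then at most $C(1+\log_+(\delta_k/d(x,y)))$, and the sum is at least a constant multiple of this. This proves \eqref{eq:err}.

Define a bounded kernel by
$$
F(x,y):=\begin{cases}g_{Q(x)}(x,y)&\text{if }\kappa(x)\ge\kappa(y),\\ g_{Q(y)}(y,x)&\text{if }\kappa(x)<\kappa(y).\end{cases}
$$
For $x\in Q^\circ$, the first line is a polynomial in $x$ of degree less than $\nu$, with coefficients depending on $y$. The second line has the same form with $x$ and $y$ exchanged. So $F$ defines an operator of rank at most $C|\cF|$. By \eqref{eq:err} and the symmetry of $G$,
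$$
|G(x,y)-F(x,y)|\le C\sum_{l\ge\max(\kappa(x),\kappa(y))}\big(1+d(x,y)/\delta_l\big)^{-\nu}\le C\sum_{P,P'}\Omega_{PP'}\,\chi_{P^\circ}(x)\chi_{P'^\circ}(y).
$$
Here $\Omega_{PP'}=(1+\dist(P,P')/\delta_l)^{-\nu}$ if $P,P'\in\cD_l$, and $\Omega_{PP'}=0$ if the generations differ. Since $\nu>n'$, the symmetric matrix $\Omega$ has row sums at most $C$, so $\|\Omega\|\le C$.

Let $B$ map the basis vector indexed by $P$ to $\chi_{P^\circ}$. Then $BB^*$ is the operator $X$ of Lemma \ref{lem:tree}, and the last kernel above is that of $B\Omega B^*$. By the domination principle,
$$
\|K-F\|_q\le C\|B\Omega B^*\|_q\le C\|X\|_q\le C_q\,\cE(\cF)^{1/q}.
$$
Thus $K$ is compact and $N(t;K)\le\operatorname{rank}F+t^{-q}\|K-F\|_q^q$. Lemma \ref{lem:K} completes the proof.
\end{proof}

\subsection{Choice of the Stopping Family}

Call $\cF$ \emph{$\tau$-admissible} if $\ell(P)m(P)\le\tau$ for every cube $P$. Enlarging $\cF$ cannot increase $\ell(P)$ or $m(P)$, so it preserves admissibility.

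\begin{lemma}\label{lem:greedy}
If $\Pi_\mu(t)<\infty$, there is a $Ct$-admissible stopping family with $|\cF|\le C\,\Pi_\mu(t)$.
\end{lemma}
\begin{proof}
We first show that there is $k_0$ with $\log(R/r)\mu(B(x,r))\le t$ whenever $2r\le R\le\delta_{k_0}$. Suppose not. As $\mu$ has no atoms, $\sup_x\mu(B(x,R))\to0$ as $R\to0$. Given a packing with all weights above $t$, we could therefore place in front of it a triple of weight above $t$, with $R$ so small that the other weights stay above $t$. This contradicts $\Pi_\mu(t)<\infty$.

Now build a packing in stages $k=k_0,k_0-1,\dots,1$. At stage $k$, keep appending triples of the form $(x,r,\delta_k)$ as long as one can be appended with weight above $t$. At most $\Pi_\mu(t)$ triples are chosen in all. Let $U_k$ be the union of the chosen balls $B(x_j,R_j)$ with $R_j\le\delta_k$. By construction, and by the choice of $k_0$ when $k>k_0$,
\begin{equation}\label{eq:greedy}
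\log(\delta_k/r)\,\mu\big(B(x,r)\setminus U_k\big)\le t\qquad\text{for all }k\ge1,\ x\in M,\ r\le\delta_k/2 .
\end{equation}
Let $\cF$ consist of $\cD_0$ and, for each $k$, the cubes of $\cD_k$ that meet a chosen ball $B(x_j,R_j)$ with $R_j=\delta_k$. Then $|\cF|\le C\,\Pi_\mu(t)$.

Let $P\in\cD_l$ and $\pi P\in\cD_k$. We have $\kappa=k$ on $P^\circ$ and $\kappa\ge k+1$ on $U_{k+1}$. So $P^\circ\subset B(x,\delta_l)\setminus U_{k+1}$ for any $x\in P$. If $\ell(P)\ge3$, then \eqref{eq:greedy}, with $k+1$ in place of $k$, gives $(\ell(P)-2)\,m(P)\log2\le t$. If $\ell(P)\le2$, then $P^\circ$ is a union of at most $C$ sets $P'^\circ$ with $\ell(P')=3$. In both cases $\ell(P)m(P)\le Ct$.
\end{proof}

Admissibility at one level does not bound $\cE(\cF)$, so we compare successive levels. Let $\cE_D(\cF)$ be the part of the sum $\cE(\cF)$ with $\gen P\le D$.

\begin{lemma}\label{lem:refine}
Let $\cF\subset\cF'$ be stopping families, with $\cF$ $\tau$-admissible. Then
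$$
\cE_D(\cF)\le\tau^{q-1}(D+1)\mu(M),\qquad\cE_D(\cF)\le4^{q-1}\cE_D(\cF')+(2\tau)^q\,\#(\cF'\setminus\cF).
$$
\end{lemma}
\begin{proof}
The first bound holds because each term is at most $\tau^{q-1}m(P)$.

For the second, let primes on $\pi$, $\ell$ and $m$ refer to $\cF'$. We have $m(P)=m'(P)+m''(P)$. Here $m''(P)$ is the sum of $m'(Q)$ over the cubes $Q\in\cF'\setminus\cF$ that are strict descendants of $P$ with $\pi Q=\pi P$. Each such $Q$ occurs for $\ell(Q)-1$ cubes $P$, and $\ell(Q)m'(Q)\le\ell(Q)m(Q)\le\tau$. Hence
$$
\sum_P\ell(P)^{q-1}m''(P)^q\le\tau^{q-1}\sum_Pm''(P)\le\tau^q\,\#(\cF'\setminus\cF).
$$
Next consider the sum of $\ell(P)^{q-1}m'(P)^q$ over $\gen P\le D$. The cubes with $\ell(P)\le2\ell'(P)$ contribute at most $2^{q-1}\cE_D(\cF')$. For any other cube $P$, the cube $Q=\pi'P$ lies in $\cF'\setminus\cF$. Moreover $\ell(P)=\ell'(P)+\ell(Q)-1$, so $\ell'(P)<\ell(Q)$. These cubes contribute at most
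$$
\tau^{q-1}\sum_{Q\in\cF'\setminus\cF}\ \sum_{\substack{\pi'P=Q\\ \ell'(P)<\ell(Q)}}m'(P)\le\tau^{q-1}\sum_{Q\in\cF'\setminus\cF}\ell(Q)m'(Q)\le\tau^q\,\#(\cF'\setminus\cF).
$$
Combine these bounds using $m^q\le2^{q-1}(m'^q+m''^q)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weak}}

For the first inequality in \eqref{eq:two} we may assume that $S_\mu$ is compact. If a packing of length $J$ has all weights above $t$, Proposition \ref{prop:lower} gives $\prod_{j\le J}(C\lambda_j(S_\mu)/t)\ge1$. Replacing $C$ by $eC$ and taking logarithms,
$$
J\le\sum_j\log_+\frac{C\lambda_j(S_\mu)}t=\int_{t/C}^\infty N_\mu(\tau)\frac{d\tau}\tau .
$$

For the second inequality, assume that its right side is finite, and fix an even $q\ge2p$. Let $\cF_i$ be the union of the families given by Lemma \ref{lem:greedy} at the levels $t,16^{-1}t,\dots,16^{-i}t$. Then $\cF_i$ is $C16^{-i}t$-admissible, and $\#(\cF_{i+1}\setminus\cF_i)\le C\,\Pi_\mu(16^{-i-1}t)$. Iterating the second bound of Lemma \ref{lem:refine} gives
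$$
\cE_D(\cF_0)\le4^{(q-1)I}\cE_D(\cF_I)+C_q\,t^q\sum_{i<I}4^{(q-1)i}16^{-qi}\,\Pi_\mu(16^{-i-1}t).
$$
By the first bound of that lemma, the first term tends to $0$ as $I\to\infty$. Also $4^{(q-1)i}16^{-qi}\le16^{-pi}$. Letting $I\to\infty$ and then $D\to\infty$, we obtain
$$
\cE(\cF_0)\le C_p\,t^q\sum_{i\ge1}16^{-pi}\,\Pi_\mu(16^{-i}t).
$$
Since $|\cF_0|\le C\,\Pi_\mu(t)$, Proposition \ref{prop:rank} gives the second inequality in \eqref{eq:two}.

The left inequality in \eqref{eq:norm} follows from the first inequality in \eqref{eq:two}. The right one follows from the second, applied with $p+1$ in place of $p$. The same argument works for upper limits, because for compact $S_\mu$ and fixed $t_1>0$ the integral $\int_{t_1}^\infty N_\mu(\tau)\,d\tau/\tau$ is finite. \qed

\section{Proofs for Integrable Functions}\label{sec:fun}

For $0\le f\in L^1(M)$ and $a>0$, write $f^a:=f\chi_{\{f>a\}}$ and $f_a:=f-f^a$. Since $S_f\ge S_{f_a}$, Theorem \ref{thm:known} for bounded functions gives
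\begin{equation}\label{eq:fatou}
\liminf_{t\to0}tN_f(t)\ge c\int f\,dx,\qquad\text{and}\qquad\Tr_\omega(S_f)\ge c\int f\,dx\quad\text{if }S_f\in\cM .
\end{equation}

\subsection*{Proof of Corollary \ref{cor:connes}}

The equivalence is a special case of Theorem \ref{thm:zeta}. Suppose \eqref{eq:connes} holds for $f$, and let $0\le g\le f$. The second inequality in \eqref{eq:fatou} holds for $g$ and for $f-g$, and the sum of these two inequalities is an equality. So \eqref{eq:connes} holds for $g$. A complex function with $|g|\le f$ is a linear combination of four such functions. \qed

\subsection*{Proof of Theorem \ref{thm:weyl}}

Set $D(f):=\limsup_{t\to0}tN_f(t)$. We first split off the Weyl term. A splitting of this type, with a radial part in the role of $f^b$, appears in \cite{BL,LS2}.

\begin{lemma}\label{lem:add}
$D(f)=c\int f\,dx+\lim_{b\to\infty}D(f^b)$.
\end{lemma}
\begin{proof}
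The limit exists by monotonicity. If $S_f$ is not compact, then no $S_{f^b}$ is, and both sides are infinite. So assume $S_f$ is compact.

Let $\varphi_j$ be orthonormal eigenfunctions of $T_\Delta$, with eigenvalues $\tau_j\le1$. The bound $k_r(x,x)\le C$, with $r=R_0\tau^{1/n}$, gives
\begin{equation}\label{eq:local}
\sum_{\tau_j>\tau}|\varphi_j(x)|^2\le C/\tau .
\end{equation}
Fix $\epsilon\in(0,\frac13)$, and choose $a$ with $c\int f^a<\epsilon^3$. For $b>a$ write $f=g+g'+h$, where $g=f_a$ and $h=f^b$. Then $A_f=A_g+A_{g'}+A_h$, and the three terms have mutually orthogonal ranges in $L^2(M,f\,dx)$. Let $\eta\in(0,1)$, and let $\mathsf P$ be the spectral projection of $T_\Delta$ for $(\eta t,\infty)$. We estimate three error terms.
\begin{itemize}
\item We have $\|A_g(1-\mathsf P)\|^2\le a\eta t$, which is less than $\epsilon^2t$ if $\eta$ is small.
\item By Theorem \ref{thm:known}, $N(\epsilon\sqrt t;A_{g'})=N_{g'}(\epsilon^2t)\le\epsilon/t$ for small $t$.
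\item By \eqref{eq:local}, the part of $\mathsf P$ belonging to $(t/\eta,\infty)$ has rank at most $C\eta/t$. On the remaining part, the squared Hilbert--Schmidt norm of $A_h$ is
$$
\sum_{\eta t<\tau_j\le t/\eta}\tau_j\int h|\varphi_j|^2dx\le C\log(2/\eta)\,\|h\|_1 .
$$
Choosing first $\eta$ small and then $b$ large, we get $N(\epsilon\sqrt t;A_h\mathsf P)\le\epsilon/t$ for all $t$.
\end{itemize}
The operator $X=A_g\mathsf P+A_h(1-\mathsf P)$ differs from $A_f$ by the sum of these three errors. It is an orthogonal direct sum, so
$$
N(\sqrt t;X)=N(\sqrt t;A_g\mathsf P)+N(\sqrt t;A_h(1-\mathsf P)).
$$
For small $t$, Ky Fan's inequality now gives
\begin{gather*}
N_f((1+3\epsilon)^2t)\le N(\sqrt t;X)+2\epsilon/t\le N_g(t)+N_h(t)+2\epsilon/t,\\
N_g((1+\epsilon)^2t)+N_h((1+\epsilon)^2t)\le N(\sqrt t;X)+\epsilon/t\le N_f((1-3\epsilon)^2t)+3\epsilon/t .
\end{gather*}
Multiply by $t$ and take upper limits, using $tN_g(t)\to c\int g$. Then let $b\to\infty$ and $\epsilon\to0$.
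\end{proof}

\begin{lemma}\label{lem:bounded}
If $0\le g\le a$ and $L\ge2$, then $\Pi_g(t,L)\le Ca\,e^{-L/2}/t$.
\end{lemma}
\begin{proof}
Take a packing with all weights above $t$ and all moduli $L_j\ge L$. Then
$$
t<CaL_jr_j^n=CaL_je^{-nL_j}R_j^n\le Ca\,e^{-L/2}R_j^n ,
$$
which bounds every $R_j$ from below. Suppose $i<j$ and $R_i,R_j\in(R,2R]$. Since $E_j$ is not empty, $d(x_i,x_j)\ge R_i-r_j\ge R/2$. So at most $CR^{-n}$ triples have $R_j\in(R,2R]$. Summing over dyadic values of $R$ above the lower bound proves the claim.
\end{proof}

We now compare $\lim_bD(f^b)$ with $\dd(f)$. In a packing for $f^b$ with all weights above $t$, a triple of modulus less than $L$ has $\int_{E_j}f^b>t/L$. The $E_j$ are disjoint, so
$$
\Pi_{f^b}(t)\le\Pi_f(t,L)+L\|f^b\|_1/t .
$$
Apply Theorem \ref{thm:weak}, and let $b\to\infty$ and then $L\to\infty$. This gives $\lim_bD(f^b)\le C\,\dd(f)$.

Conversely, a triple with weight above $2t$ for $f$ has weight above $t$ for $f_b$ or for $f^b$. Hence
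$$
\Pi_f(2t,L)\le\Pi_{f_b}(t,L)+\Pi_{f^b}(t).
$$
Lemma \ref{lem:bounded} and Theorem \ref{thm:weak} give $\dd(f)\le CD(f^b)$ for every $b$. With Lemma \ref{lem:add} and \eqref{eq:fatou}, this proves the inequalities of the theorem.

Finally, let $\dd(f)=0$ and let $g$ be real with $|g|\le f$. The function $g_1=g\chi_{\{f\le b\}}$ is bounded, and $-S_{f^b}\le S_g-S_{g_1}\le S_{f^b}$. For $0<\epsilon<1$, the min-max principle gives
$$
N_\pm((1+\epsilon)t;S_{g_1})-N_{f^b}(\epsilon t)\le N_\pm(t;S_g)\le N_\pm((1-\epsilon)t;S_{g_1})+N_{f^b}(\epsilon t).
$$
Apply Theorem \ref{thm:known} to $g_1$. Then let $b\to\infty$, so that $D(f^b)\to0$, and let $\epsilon\to0$. \qed

\subsection*{Proof of Theorem \ref{thm:ri}}

Let $\theta=s-1\in(0,1)$, and let $g$ be equimeasurable with $f$. The set where $g>2^{jn/2}\|f\|_1$ has volume at most $2^{-jn/2}$, and cubes of $\cD_j$ have volume at most $C2^{-jn}$. Splitting $g$ at this height gives
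$$
\sum_{Q\in\cD_j}\Big(\int_Qg\Big)^s\le C2^{-jn\theta/2}\|f\|_1^s+2\Phi_f(2^{-jn/2})^s .
$$
Multiply by $j^\theta$, sum over $j$, and use Lemma \ref{lem:ZZ}. We obtain
\begin{equation}\label{eq:riup}
Z_g(s)\le C\theta^{-1}\|f\|_1^s+CY_f(s).
\end{equation}

Fix $x_0$ and let $\tilde f(x):=f^*(\vol B(x_0,d(x_0,x)))$, which is equimeasurable with $f$. For $x\in B(x_0,r/2)$ we have $B(x,r)\supset B(x_0,r/2)$. By concavity of $\Phi_f$, the integral of $\tilde f$ over $B(x_0,r/2)$ is at least $\Phi_f(r^n)/C$ for $r<1$. Hence
\begin{equation}\label{eq:rilow}
Z_{\tilde f}(s)\ge Y_f(s)/C .
\end{equation}

(i) This follows from \eqref{eq:riup}, \eqref{eq:rilow} and Theorem \ref{thm:zeta}.

(ii) We have $y(f^a)=y(f)$ for every $a$. Indeed, either $\Phi_{f^a}=\Phi_f$ near $0$, or $f^a=0$ and both values vanish.

If $y(f)=0$, then \eqref{eq:riup} and Theorems \ref{thm:zeta} and \ref{thm:res} give $\Tr_\omega(S_{g^a})\le C\|f^a\|_1$. Since \eqref{eq:connes} holds for $g_a$, letting $a\to\infty$ proves it for $g$.

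Conversely, suppose \eqref{eq:connes} holds for $\tilde f$ and all $\omega$. By Corollary \ref{cor:connes} it holds for $\tilde f^a$, and so $\theta Z_{\tilde f^a}(s)\to\|f^a\|_1/n$. By \eqref{eq:rilow} applied to $f^a$, we get $y(f)=y(f^a)\le C\|f^a\|_1$. This tends to $0$ as $a\to\infty$.

(iii) Sufficiency is Theorem \ref{thm:known}. Suppose $f\notin L\log L$, and normalise $\|f\|_1=1$. The set $X_k=\{2^k<f\le2^{k+1}\}$ has volume at most $2^{-k}$, and the masses $m_k=\int_{X_k}f$ satisfy $\sum km_k=\infty$. For large $k$ choose pairwise disjoint balls $O_k$ of radius $2^{-k/(2n)}$; this is possible because the radii are summable.

Given integers $J_k\ge1$, each $O_k$ contains $J_k$ disjoint balls of radius $C^{-1}2^{-k/(2n)}J_k^{-1/n}$. Inside each of them take the concentric ball of volume $\vol(X_k)/J_k$, whose radius is at most $C2^{-k/n}J_k^{-1/n}$. On each of these small balls, let $g$ have the distribution of $f|_{X_k}$ scaled by $1/J_k$. Place the remaining values of $f$ on the rest of $M$. For large $k$ this produces $J_k$ triples of weight at least $\gamma km_k/J_k$, where $\gamma>0$ depends only on $M$. All the outer balls are disjoint.

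It remains to choose the $J_k$. Take disjoint finite sets $I_i$ of large indices with $m_k>0$, such that $\sum_{k\in I_i}km_k\ge i$. Take $0<t_i\le\frac\gamma2\min_{k\in I_i}km_k$, and set $J_k=\lfloor\gamma km_k/(2t_i)\rfloor$ for $k\in I_i$, and $J_k=1$ for all other $k$. Then
$$
t_i\,\Pi_g(t_i)\ge t_i\sum_{k\in I_i}J_k\ge\gamma i/4 .
$$
By Theorem \ref{thm:weak}, $S_g\notin\cL^{1,\infty}$. \qed

\subsection*{Proof of Corollary \ref{cor:schr}}

The Dirichlet integral is conformally invariant. Also, logarithmic cut-offs at the pole approximate a smooth function on the sphere $M$ both in $H^1$ and in $L^2(M,f\,dx)$. So $\mathcal N(\alpha)$ is the negative index of the form $\int(|\nabla u|^2-\alpha f|u|^2)$ on $C^\infty(M)$.

If $\mathcal N(\alpha)<\infty$ for some $\alpha>0$, then $A_f$ is bounded. To see this, note that $\alpha\int f|u|^2\le\int|\nabla u|^2$ on a subspace of $C^\infty(M)$ of finite codimension. By Fatou's lemma the inequality holds on its closure in $H^1$. This closure has a finite-dimensional complement consisting of smooth functions, so $H^1$ embeds boundedly in $L^2(M,f\,dx)$.

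Let $k_\epsilon$ be the number of eigenvalues of $\Delta$ below $1/\epsilon$. On the orthogonal complement of their eigenfunctions, $\|T_\Delta^{-1/2}u\|_2^2\le(1+\epsilon)\int|\nabla u|^2$. For bounded $A_f$, the min-max principle therefore gives
$$
N_f(1/\alpha)\le\mathcal N(\alpha)\le k_\epsilon+N_f\big(1/((1+\epsilon)\alpha)\big),
$$
where $N_f(t)$ is read as the rank of the spectral projection of $S_f$ for $(t,\infty)$. In particular, $\mathcal N(\alpha)$ is finite for all $\alpha$ if and only if $S_f$ is compact. Since $c=1/(4\pi)$ for $n=2$, the corollary follows from Theorems \ref{thm:weak} and \ref{thm:weyl}. \qed

\end{document}
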